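**Abstract**

Claude

*Autonomous unpublished manuscript*

We prove that the invariant trace field of the totally geodesic boundary of an oriented hyperbolic four-manifold of finite volume is stable under complex conjugation. Hence there are hyperbolic three-manifolds, the Weeks manifold among them, no finite cover of which bounds geometrically. The same conclusion holds for all but finitely many Dehn fillings of any one-cusped manifold, and for all trialitarian manifolds in dimension seven. We also show that the geometric cobordism group of closed hyperbolic three-manifolds has infinite rank.

# Secondary Classes and Geometric Boundaries

## 1. THE THEOREM

**1.1.** All hyperbolic manifolds in this paper are complete, oriented and of finite volume. A connected hyperbolic $n$-manifold $M$ *bounds geometrically* if it is isometric to the whole boundary of a hyperbolic $(n+1)$-manifold $W$ with totally geodesic boundary.

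Long and Reid [15] constructed such $M$ in every dimension, and Slavich [20] showed that the figure-eight knot complement is one. Kolpakov, Reid and Slavich [13] proved that every arithmetic manifold of simplest type has a finite cover which embeds geodesically in one dimension higher. This leads to the following question.

*Does every hyperbolic manifold have a finite cover which bounds geometrically?*

To our knowledge the question has been open in every dimension $n\ge3$. Manifolds which do not themselves bound are known, but the obstructions do not control covers. The cusp shape obstruction of Kolpakov, Reid and Riolo [12] disappears when the cusps can be matched in isometric pairs. The Stiefel–Whitney numbers used by Chen [5] vanish on covers of even degree.

Long and Reid [14] showed that a closed three-manifold bounding a compact $W$ has integral $\eta$-invariant. This would exclude all covers of $M$ if $\eta(M)$, or equivalently the Chern–Simons invariant, were irrational. We know of no specific hyperbolic manifold for which irrationality has been proved.

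Let $M$ be a hyperbolic three-manifold with holonomy $\rho:\pi_1(M)\to PSL_2(\mathbb C)$. Its *invariant trace field* is
$$k(M)=\mathbb Q\big(\operatorname{tr}^2\rho(\gamma):\gamma\in\pi_1(M)\big)\subset\mathbb C .$$
This is a non-real number field. It does not change under finite covers, and reversal of orientation replaces it by its complex conjugate [16]. Neumann and Yang [17] conjectured that the Chern–Simons invariant is irrational when $k\cap\bar k\subset\mathbb R$. The following result answers the question in the negative, with no conjecture and under a weaker condition on the field.

**Main Theorem A.** *Let $W$ be a hyperbolic four-manifold with totally geodesic boundary $M_1\sqcup\dots\sqcup M_r$, taken with the boundary orientation. Then the compositum of the fields $k(M_i)$ is stable under complex conjugation.*

*In particular, if $k(M)\neq\overline{k(M)}$, then no manifold commensurable with $M$ bounds geometrically. This applies whenever $k(M)$ has odd degree.*

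**1.2.** The method comes from Reznikov's proof of the Bloch conjecture [19]. He does not attack the Chern–Simons class of a representation directly. He controls it by the volume classes of all Galois conjugates of the representation, and kills those by geometry. His Section 6 compares $\rho$ with $\bar\rho$ in this way to obtain rationality.

We use the conjugate volumes as an obstruction. For an automorphism $\sigma$ of the field $\mathbb C$ put
$$\Phi_M(\sigma)=\operatorname{Vol}(\sigma\rho)+\operatorname{Vol}(\sigma\bar\rho).$$
The representation $\rho$ does not extend over $W$, but $(\rho\otimes\bar\rho)\oplus1$ does, and so do its conjugates. The Stokes formula then gives $\Phi_{\partial W}=0$, and volume rigidity turns this into a statement about fields. The argument is completed in Section 4.

There are two other precedents. Neumann and Yang [17] studied the action of complex conjugation on Bloch invariants. Dupont and Sah [7] used the volume of a Galois conjugate in place of an irrationality statement, in a problem about spherical simplices.

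In Section 5 we combine $\Phi$ with the equidistribution of points of small height to show that the obstruction is typical.

**Theorem B.** *Let $N$ be a hyperbolic three-manifold with one cusp. Only finitely many hyperbolic Dehn fillings of $N$ are commensurable with a manifold which bounds geometrically.*

Let $\Omega$ be the abelian group generated by the closed connected hyperbolic three-manifolds, with the relations $[M]+[-M]=0$ and $[\partial W]=0$.

**Theorem C.** *The group $\Omega$ has infinite rank.*

Section 6 treats a second dimension.

**Theorem D.** *No arithmetic hyperbolic seven-manifold of trialitarian type bounds geometrically. Since this class is closed under finite covers, the question of 1.1 has a negative answer in dimension seven as well.*

We do not prove a converse to Theorem A, nor the irrationality of any Chern–Simons invariant. The orientability of $W$ is essential to the argument.

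## 2. VOLUMES OF CONJUGATE REPRESENTATIONS

**2.1.** Let $M$ be a connected hyperbolic three-manifold and let $r:\pi_1(M)\to PSL_2(\mathbb C)$ be a representation. Choose a smooth $r$-equivariant map $D:\tilde M\to\mathbb H^3$. On each cusp we require $D$ to send the rays going out the cusp to geodesic rays ending at one fixed point of the peripheral group. Put
$$\operatorname{Vol}(r)=\int_M D^*\mathrm{vol}.$$
This number depends only on the conjugacy class of $r$ [6], [8]. It is multiplied by the degree under finite covers, and $\operatorname{Vol}(\bar r)=-\operatorname{Vol}(r)$.

**Theorem** (Gromov, Thurston, Goldman, see [6]; Francaviglia [8] for cusped $M$). *One has $\operatorname{Vol}(r)\le\operatorname{Vol}(M)$, with equality if and only if $r$ is conjugate in $PSL_2(\mathbb C)$ to the holonomy $\rho$.*

For closed $M$ the inequality is also Theorem B of [19].

**2.2.** For $\sigma\in\operatorname{Aut}(\mathbb C)$ we write $\sigma r$ for the representation obtained by applying $\sigma$ to matrix entries. Thus $\sigma\bar\rho$ means complex conjugation followed by $\sigma$. The function $\Phi_M$ of 1.2 is multiplied by the degree under finite covers. The holonomy of $-M$ is $\bar\rho$, so $\Phi_{-M}=-\Phi_M$. Hence the condition $\Phi_M\equiv0$ depends only on the commensurability class of $M$.

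**2.3.** Suppose that $\operatorname{tr}^2r=\operatorname{tr}^2r'$ and that $\operatorname{Ad}r$ is irreducible. Then $r$ and $r'$ are conjugate. Indeed, their adjoint representations have the same character, so they are conjugate by some $g\in GL_3(\mathbb C)$. By Schur's lemma $g$ preserves the Killing form up to a scalar. A multiple of $g$ therefore lies in $SO_3(\mathbb C)=\operatorname{Ad}PSL_2(\mathbb C)$.

**2.4. Lemma.** *Suppose $\sigma$ fixes $k(M)$ pointwise. Then $\Phi_M(\sigma)\ge0$, with equality if and only if $\sigma$ fixes $\overline{k(M)}$ pointwise.*

*Proof.* By 2.3, $\sigma\rho$ is conjugate to $\rho$. Put $r=\overline{\sigma\bar\rho}$. Then
$$\Phi_M(\sigma)=\operatorname{Vol}(M)-\operatorname{Vol}(r).$$
By 2.1 this is nonnegative, and it is zero exactly when $r$ is conjugate to $\rho$. By 2.3 that happens exactly when $\operatorname{tr}^2r=\operatorname{tr}^2\rho$, which says that $\sigma$ fixes every $\operatorname{tr}^2\bar\rho(\gamma)$. $\square$

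## 3. REGULATORS ON A MANIFOLD WITH GEODESIC BOUNDARY

**3.1.** Let $(E,\nabla)$ be a flat complex vector bundle with a Hermitian metric $h$. Define an endomorphism-valued one-form $\theta$ by $(\nabla h)(a,b)=2h(a,\theta b)$. In a flat frame $\theta=\frac12h^{-1}dh$. For odd $n$ put
$$\beta_n(h)=\operatorname{Tr}\theta^n .$$
This form is closed, since $d\theta=-2\theta^2$ in a flat frame and even powers of $\theta$ have trace zero. Up to a constant it represents the Borel class of $E$. It is additive for orthogonal direct sums. Its integral over a closed oriented $n$-manifold $X$ does not depend on $h$, by the Stokes formula on $X\times[0,1]$.

**3.2. Examples**

**3.2.1. Rank two.** The positive Hermitian forms of determinant one on $\mathbb C^2$ make up the space $\mathbb H^3$. At the standard form, $\theta=\frac12\sum s_i\,dx_i$, where the $s_i$ are the Pauli matrices, and $\operatorname{Tr}(s_1s_2s_3)\ne0$. By invariance, $\beta_3=\kappa\cdot\mathrm{vol}$ on $\mathbb H^3$ with a constant $\kappa\neq0$.

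**3.2.2. Tensor products.** Let $h_1,h_2$ be metrics on flat bundles of rank two. For $h_1\otimes h_2$ we have $\theta=A+B$, where $A=\theta_1\otimes1$ and $B=1\otimes\theta_2$ anticommute. So $\theta^3=A^3+A^2B+B^2A+B^3$. The mixed terms have trace zero, because $\operatorname{Tr}\theta_i^2=0$. Hence
$$\beta_3(h_1\otimes h_2)=2\beta_3(h_1)+2\beta_3(h_2).$$

**3.2.3. Half-spin representations.** Let $S$ be one of the two half-spin representations of $\operatorname{Spin}(7,1)$. A $\operatorname{Spin}(7)$-invariant Hermitian form on $S$ gives an equivariant metric on $\mathbb H^7\times S$. At the base point $\theta=\frac12\sum_{i=1}^7\gamma_i\,dx_i$, where the $dx_i$ are orthonormal and $\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}$. Therefore
$$\beta_7=2^{-7}\,7!\,\operatorname{Tr}(\gamma_1\cdots\gamma_7)\cdot\mathrm{vol}.$$
The product $\gamma_1\cdots\gamma_7$ is invertible and commutes with all $\gamma_i$. The $\gamma_i$ generate the image of the Lie algebra, so by Schur's lemma the product is a nonzero scalar. Thus $\beta_7$ is a nonzero constant multiple of the volume form.

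**3.3.** Let $n\ge3$ be odd and let $W$ be a connected hyperbolic $(n+1)$-manifold with totally geodesic boundary. Write
$$\mathrm{hol}:\pi_1(W)\to SO_0(n+1,1)\subset GL_{n+2}(\mathbb C)$$
for its holonomy. Fix $\sigma\in\operatorname{Aut}(\mathbb C)$ and let $E$ be the flat bundle with monodromy $\sigma\,\mathrm{hol}$. If $W$ is compact, then $\int_{\partial W}\beta_n=0$ by the Stokes formula. We now allow cusps.

Choose cusp neighbourhoods in the double of $W$ which are invariant under the reflection. This gives a decomposition
$$W=W_0\cup\big(Q\times[0,\infty)\big),$$
where $W_0$ is compact and $Q$ is a compact flat $n$-manifold, possibly disconnected and with boundary. The cusps of $\partial W$ are $\partial Q\times[0,\infty)$. Put $W_s=W_0\cup(Q\times[0,s])$.

The holonomy of a component of $Q$ fixes a light-like vector $e$ and preserves the flag $\mathbb Ce\subset e^\perp\subset\mathbb C^{n+2}$. By Bieberbach's theorem it acts on the associated graded space through a finite group. Applying $\sigma$, we obtain flat subbundles
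$$0=F_0\subset F_1\subset F_2\subset F_3=E|_Q$$
such that $\operatorname{gr}E=\bigoplus F_j/F_{j-1}$ has finite monodromy.

A metric $h^0$ on $E|_Q$ induces a metric $\operatorname{gr}h^0$ on $\operatorname{gr}E$. It also gives an orthogonal splitting $E|_Q=G_1\oplus G_2\oplus G_3$, with $G_j=F_j\cap F_{j-1}^\perp$. Let $h^s$ be the metric obtained by multiplying $h^0$ by $e^{-2s},1,e^{2s}$ on $G_1,G_2,G_3$ respectively.

We identify $E|_{Q\times\{s\}}$ with $E|_Q$ by parallel transport. Call a metric on $E$ *tapered* if, for some $h^0$, it equals $h^s$ on $Q\times\{s\}$ for all large $s$. Tapered metrics on $E|_{\partial W}$ are defined in the same way, with $\partial Q$ in place of $Q$.

**3.4. Lemma.** *Let $h$ be a tapered metric on $E|_{\partial W}$ such that $\operatorname{gr}h^0$ is parallel on $\partial Q$. Then*
$$\lim_{s\to\infty}\int_{\partial W\cap W_s}\beta_n(h)=0 .$$
*In particular, if $\partial W$ is closed, then $\int_{\partial W}\beta_n(h)=0$ for every metric $h$.*

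*Proof.* Extend $h^0$ from $\partial Q$ to $Q$. A partition of unity then extends $h$ to a tapered metric on $E$. By the Stokes formula on $W_s$, it suffices to show that $\int_Q\beta_n(h^s)\to0$.

In the splitting $\bigoplus G_j$ write $\nabla=\nabla^{\rm gr}+A$, where $A$ maps $G_j$ into $F_{j-1}$. Then
$$\theta(h^s)=\theta(\operatorname{gr}h^0)-\tfrac12(A+A^*),$$
with the adjoint taken for $h^s$. In the norm given by $h^s$, the first term has size independent of $s$, and $A$ has size $O(e^{-s})$. So $\beta_n(h^s)\to\beta_n(\operatorname{gr}h^0)$ uniformly on $Q$.

Pass to a finite cover $Q'$ on which $\operatorname{gr}E$ is trivial. There $\operatorname{gr}h^0$ is a map to the convex cone of positive Hermitian matrices. The form $\beta_n(\operatorname{gr}h^0)$ is pulled back from a closed, hence exact, form on this cone. The map is locally constant on $\partial Q'$, so the integral over $Q'$ is zero by the Stokes formula. $\square$

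## 4. PROOF OF THE MAIN THEOREM

**4.1. Fundamental lemma.** *In the situation of Theorem A, for every $\sigma\in\operatorname{Aut}(\mathbb C)$,*
$$\sum_{i=1}^r\Phi_{M_i}(\sigma)=0 .$$

*Proof.* We may assume $W$ connected. Let $M$ be one of the $M_i$, with holonomy $\rho$. The group $\mathrm{hol}(\pi_1M)$ preserves a hyperplane of $\mathbb H^4$ and each of its sides. So it lies in a conjugate of $SO_0(3,1)=PSL_2(\mathbb C)$.

The action of $PSL_2(\mathbb C)$ on $\mathbb R^{3,1}$ is its action on Hermitian $2\times2$ matrices, whose complexification is $g\mapsto g\otimes\bar g$. Hence $E|_M$ has monodromy conjugate to
$$(\sigma\rho\otimes\sigma\bar\rho)\oplus1 .$$
Here both factors are formed from the same lift of $\rho(\gamma)$ to $SL_2(\mathbb C)$, so the sign of the lift cancels.

Choose maps $D_1,D_2:\tilde M\to\mathbb H^3$ as in 2.1 for $\sigma\rho$ and $\sigma\bar\rho$. Regard them as families $h_1,h_2$ of Hermitian forms of determinant one. Then $h=(h_1\otimes h_2)\oplus1$ is a metric on $E|_M$. By 3.2.1 and 3.2.2,
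$$\int_M\beta_3(h)=2\kappa\,\Phi_M(\sigma).\tag{1}$$

It remains to choose the $D_j$ so that 3.4 applies. Both representations send a peripheral group to parabolic elements. So in suitable upper half-space coordinates we can take $D_j(x,s)=(\zeta_j(x),e^s)$ on the cusp, with $\zeta_j$ an equivariant affine map to $\mathbb C$. For $h_j$ the vectors $(1,0)$ and $(\zeta_j,1)$ are then orthogonal, with squared norms $e^{-s}$ and $e^s$.

The line $F_1$ is spanned by $(1,0)\otimes(1,0)$. The space $G_2$ is spanned by the two mixed products and the trivial summand, and $G_3$ by $(\zeta_1,1)\otimes(\zeta_2,1)$. So $h$ is tapered. The images of these five vectors in $\operatorname{gr}E$ form a flat frame, orthonormal for $\operatorname{gr}h^0$. Thus $\operatorname{gr}h^0$ is parallel.

Summing (1) over the components and applying 3.4 proves the lemma. $\square$

**4.2.** We can now prove Theorem A. Let $K$ be the compositum of the $k(M_i)$, and let $\sigma\in\operatorname{Aut}(\mathbb C/K)$. By 2.4 every $\Phi_{M_i}(\sigma)$ is nonnegative, and by 4.1 their sum is zero. So each of them is zero, and by 2.4 again $\sigma$ fixes $\bar K$ pointwise. The fixed field of $\operatorname{Aut}(\mathbb C/K)$ is $K$. Hence $\bar K\subset K$, and so $\bar K=K$.

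A manifold commensurable with $M$ has invariant trace field $k(M)$ or $\overline{k(M)}$, which gives the second assertion. Finally, a non-real field stable under conjugation has an automorphism of order two, so its degree is even. $\square$

**4.3. Examples.** The invariant trace field of the Weeks manifold is the cubic field of discriminant $-23$ [16]. For the hyperbolic twist knot with $c$ crossings the field has degree $c-2$ [10]. So no manifold commensurable with the Weeks manifold, or with the complement of one of the knots $5_2,7_2,9_2,\dots$, bounds geometrically.

**4.4. Remark.** For compact $W$ the proof used only that the sum of $\rho\otimes\bar\rho$ and a trivial representation extends to $\pi_1(W)$. So Theorem A also holds for a compact oriented conformally flat $W$ whose boundary is totally umbilic and conformal to $\bigsqcup M_i$. One uses the conformal holonomy in $SO_0(5,1)$.

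## 5. DEHN FILLINGS AND THE GEOMETRIC COBORDISM GROUP

**5.1.** This section contains the proofs of Theorems B and C. Let $N$ have one cusp, with holonomy $\rho_0$ and peripheral basis $m,l$. Write $N(p,q)$ for the filling which kills $m^pl^q$, where $p,q$ are coprime.

**Theorem** (Thurston [22], Neumann–Zagier [18]; for the volume see also [6]). *There are a holomorphic family of representations $\rho_u$ of $\pi_1(N)$, defined for small $u\in\mathbb C$, and an odd holomorphic function $v(u)=\tau u+O(u^3)$ with $\tau\notin\mathbb R$, with the following properties.*

*(a) The elements $\rho_u(m)$ and $\rho_u(l)$ have multipliers $e^u$ and $e^{v}$ at a common fixed point. The representations $\rho_u$ and $\rho_{-u}$ are conjugate. Every representation near $\rho_0$ is conjugate to some $\rho_u$ with $u$ near $0$.*

*(b) For all but finitely many $(p,q)$, the manifold $N(p,q)$ is hyperbolic with holonomy $\rho_u$, where $u$ is the small solution of $pu+qv(u)=2\pi i$.*

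*(c) The function $V(u)=\operatorname{Vol}(\rho_u)$ is real-analytic, and $V(u)=\operatorname{Vol}(N)-c|u|^2+O(|u|^4)$ with $c>0$.*

A representation of $\pi_1N(p,q)$ has the same volume as its pull-back to $\pi_1(N)$ [6], [8]. We also need the stable form of 2.1.

**Theorem** (Francaviglia–Savini [9]). *If $r_j:\pi_1(N)\to PSL_2(\mathbb C)$ satisfy $\operatorname{Vol}(r_j)\to\operatorname{Vol}(N)$, then suitable conjugates of the $r_j$ converge to $\rho_0$.*

**5.2. Lemma.** *There is $\delta>0$, independent of $(p,q)$, with the following property. Let $|u|<\delta$ and $pu+qv(u)\in2\pi i\mathbb Z$. Then every representation $r$ of $\pi_1N(p,q)$ with $\operatorname{Vol}(r)=V(u)$ is conjugate to $\rho_u$.*

*Proof.* For real $(a,b)\neq(0,0)$ put
$$w=w_{a,b}(u)=\frac{au+bv(u)}{a+b\tau}=u+\frac{b}{a+b\tau}\big(v(u)-\tau u\big).\tag{2}$$
The coefficient $b/(a+b\tau)$ is bounded by $1/|\operatorname{Im}\tau|$. So on a disc independent of $(a,b)$, the function $w$ is an odd holomorphic coordinate, and $w=u+O(u^3)$ uniformly. By (c), $V$ is an even and strictly concave function of $w$ on a disc $|w|<\delta_0$, with $\delta_0$ independent of $(a,b)$. On a diameter of this disc, the value of $V$ therefore determines $w$ up to sign.

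Take $(a,b)=(p,q)$. If $\delta$ is small, then $|w(u)|<\delta_0$ and $\operatorname{Vol}(r)$ is close to $\operatorname{Vol}(N)$. By the theorem of Francaviglia–Savini and (a), $r$ is conjugate to some $\rho_{u'}$ with $|w(u')|<\delta_0$. Since $r$ kills $m^pl^q$, we have $pu'+qv(u')\in2\pi i\mathbb Z$.

Thus $w(u)$ and $w(u')$ both lie on the diameter $\operatorname{Re}\big((p+q\tau)w\big)=0$, and $V(u)=V(u')$. It follows that $u'=\pm u$. $\square$

We shrink $\delta$ so that $\operatorname{Ad}\rho_u$ is irreducible and $v(u)/u\notin\mathbb R$ for $0<|u|<\delta$.

**5.3.** The characters of the $\rho_u$ lie on a one-dimensional component of the character variety. The functions $x=e^u$ and $y=e^v$ are algebraic on this component. So $x$, $y$ and the functions $\operatorname{tr}^2\rho_u(\gamma)$ generate the function field of a smooth projective curve $C$ over $\bar{\mathbb Q}$. Fix a non-real number field $K\subset\mathbb C$ over which $C$ and all these functions are defined.

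After shrinking $\delta$ again, we regard $U=\{|u|<\delta\}$ as a coordinate disc in $C(\mathbb C)$. Since $\tau\notin\mathbb R$, no monomial $x^ay^b$ with $(a,b)\ne(0,0)$ is constant. We use the following theorem, which was applied to Dehn fillings by Jeon [11]. Here $\mathrm{ht}$ denotes the absolute logarithmic height.

**Theorem** (Bombieri–Masser–Zannier [4, Theorem 1]). *Let an irreducible curve in $\mathbb G_m^2$ be defined over $\bar{\mathbb Q}$ and lie in no translate of a proper algebraic subgroup. Then those of its points which lie in proper algebraic subgroups have bounded height.*

Take an infinite sequence of distinct slopes $(p_j,q_j)$. Let $z_j\in U$ be the points given by 5.1(b), and let $\rho_j$ be the corresponding holonomies. Passing to a subsequence, we assume that the $z_j$ are distinct and that the directions of the vectors $(p_j,q_j)$ converge.

We have $x^{p_j}y^{q_j}=1$ at $z_j$. So $z_j$ is an algebraic point, and
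$$x(z_j)=\lambda_j^{-q_j},\qquad y(z_j)=\lambda_j^{p_j},$$
where $\lambda_j$ is a multiplier of the core curve $\gamma_j$ of the filling. In particular $\operatorname{tr}^2\rho_j(\gamma_j)=\lambda_j+\lambda_j^{-1}+2$. By the theorem there is a constant $B$ with
$$\mathrm{ht}(\lambda_j)\le \frac{B}{\|(p_j,q_j)\|}\longrightarrow0.\tag{3}$$

**5.4.** Give $\operatorname{Gal}(\bar{\mathbb Q}/K)$ its Haar probability measure, and put $\Sigma_j=\{\sigma:\sigma z_j\in U\}$.

**Lemma.** *The measure of $\Sigma_j$ has a positive lower limit as $j\to\infty$.*

The proof is the variational argument of Szpiro, Ullmo and Zhang [21]. It rests on the following inequality, in which heights and intersection numbers are normalized by $[K:\mathbb Q]$.

**Theorem** (Autissier [1]). *Let $L$ be a line bundle of positive degree on $C$, with an integral model and continuous semipositive metrics. Let $\bar L$ be obtained by multiplying the metric at one archimedean place by $e^{-F}$, where $F$ is any smooth real function. Then for every sequence of distinct algebraic points,*
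$$\liminf_j\ \mathrm{ht}_{\bar L}(z_j)\ \ge\ \frac{\bar L^2}{2\deg L}.$$

*Proof of the lemma.* Let $\nu_j$ be the uniform probability measure on the conjugates of $z_j$ over $K$. Fix a smooth function $0\le f\le1$, supported in $U$ and equal to $1$ on $|u|\le\delta/2$. It suffices to show that $\liminf\int f\,d\nu_j>0$.

For integers $(a,b)\ne(0,0)$ let $\varphi=x^ay^b$, and let $d$ be its degree. The divisors of $x$ and $y$ are linearly independent. So $d/\|(a,b)\|$ lies between two positive constants.

Let $\mu$ be the pull-back by $\varphi$ of the Haar probability measure of the unit circle, divided by $d$. In the coordinate (2) we have $\varphi=e^{(a+b\tau)w}$. Hence an arc inside $|u|\le\delta/2$ is mapped to the unit circle with total angle at least a fixed multiple of $|a+b\tau|$. Therefore
$$\int f\,d\mu\ge c_0>0,\qquad\text{with $c_0$ independent of $(a,b)$.}$$

Give $L=\varphi^*\mathcal O(1)$ the pull-back of the Weil metric. Its height function is $\mathrm{ht}\circ\varphi$, its self-intersection is zero, and its curvature is $d\cdot\mu$. Perturb the metric at the place $K\subset\mathbb C$ by $F=\varepsilon d\cdot f$, with $\varepsilon>0$. Put $\omega=2/[K:\mathbb Q]$, and let $\mathcal E\ge0$ be the Dirichlet energy of $f$. Then
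$$\mathrm{ht}_{\bar L}(z_j)=\mathrm{ht}(\varphi(z_j))+\omega\varepsilon d\int f\,d\nu_j,\qquad
\bar L^2=2\omega\varepsilon d^2\int f\,d\mu-\omega\varepsilon^2d^2\mathcal E .$$
Autissier's inequality gives
$$\liminf_j\int f\,d\nu_j\ \ge\ c_0-\frac{\varepsilon\mathcal E}2-\frac1{\omega\varepsilon}\limsup_j\frac{\mathrm{ht}(\varphi(z_j))}{d}.\tag{4}$$

By (3),
$$\frac{\mathrm{ht}(\varphi(z_j))}{d}=\frac{|bp_j-aq_j|\,\mathrm{ht}(\lambda_j)}{d}\le \mathrm{const}\cdot\frac{|bp_j-aq_j|}{\|(a,b)\|\,\|(p_j,q_j)\|}.$$
The upper limit of this quantity is arbitrarily small when the direction of $(a,b)$ is close to the limiting direction of $(p_j,q_j)$. Choose first $\varepsilon$ and then $(a,b)$ so that each subtracted term in (4) is less than $c_0/3$. $\square$

**5.5.** Suppose Theorem B is false. By 4.1 and 2.2 there is then a sequence as in 5.3 with $\Phi_{N(p_j,q_j)}\equiv0$ for all $j$.

Let $\sigma\in\Sigma_j$, extend it to $\mathbb C$, and let $u$ be the coordinate of $\sigma z_j$. By 2.3, $\sigma\rho_j$ is conjugate to $\rho_u$. We also have
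$$e^u=(\sigma\lambda_j)^{-q_j},\qquad e^{v(u)}=(\sigma\lambda_j)^{p_j}.$$
So $p_ju+q_jv(u)\in2\pi i\mathbb Z$. Moreover $u\ne0$, because $x(z_j)\neq1$. It follows that $|\sigma\lambda_j|\neq1$, for otherwise $u$ and $v(u)$ would both be imaginary and $v(u)/u$ would be real.

Put $r=\overline{\sigma\bar\rho_j}$. Since $\Phi_{N(p_j,q_j)}(\sigma)=0$,
$$\operatorname{Vol}(r)=\operatorname{Vol}(\sigma\rho_j)=V(u).$$
By 5.2, $r$ is conjugate to $\sigma\rho_j$. Comparing the values of $\operatorname{tr}^2$ on $\gamma_j$, we find $\sigma(\bar\lambda_j)=(\overline{\sigma\lambda_j})^{\pm1}$. Hence $\sigma$ sends one of the two numbers
$$\alpha_j^+=\lambda_j\bar\lambda_j,\qquad \alpha_j^-=\lambda_j/\bar\lambda_j$$
to $|\sigma\lambda_j|^2$, which lies in $I=(0,\infty)\setminus\{1\}$.

By 5.4, for all large $j$ one of $\alpha_j^\pm$ has a fixed positive proportion of its conjugates over $K$ in $I$. The same holds for conjugates over $\mathbb Q$, with the proportion divided by at most $[K:\mathbb Q]$. On the other hand $\mathrm{ht}(\alpha_j^\pm)\to0$ by (3).

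**Theorem** (Bilu [3]). *Let $\alpha_j$ be nonzero algebraic numbers, not roots of unity, with $\mathrm{ht}(\alpha_j)\to0$. Then the uniform probability measures on their conjugates converge weakly to the Haar measure of the unit circle.*

The closed half-line $[0,\infty)$ has measure zero for the limit, and a root of unity has no conjugate in $I$. So the proportion of conjugates of $\alpha_j^\pm$ lying in $I$ tends to zero. This contradiction proves Theorem B. $\square$

**5.6.** We turn to Theorem C. By 2.2 and 4.1, the rule $M\mapsto\Phi_M$ defines a homomorphism from $\Omega$ to the real functions on $\operatorname{Aut}(\mathbb C)$. We exhibit infinitely many linearly independent values.

For an integer $a>0$ the polynomial $X^3+aX+1$ is irreducible, with discriminant $-(4a^3+27)$. Its splitting field has group $S_3$. We choose such fields $L_1,L_2,\dots$ inductively.

Take a prime $P>3$ with $P\equiv2\pmod 3$ which is unramified in $L_1\cdots L_{i-1}$. Cubing is bijective modulo $P$, so we can choose $a$ such that $P$ divides $4a^3+27$ exactly once. Let $L_i$ be the corresponding splitting field. Its quadratic subfield is ramified at $P$, and every nontrivial Galois subfield of $L_i$ contains this quadratic field. So $L_i$ is linearly disjoint from $L_1\cdots L_{i-1}$.

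Let $k_i\subset L_i$ be generated by a non-real root. It has exactly one complex place, so $k_i=k(M_i)$ for some closed arithmetic manifold $M_i$ [16]. Choose $\sigma_i$ which is trivial on $L_1\cdots L_{i-1}$ and acts on $L_i$ as the transposition fixing $k_i$. It does not fix $\bar k_i$. By 2.4,
$$\Phi_{M_i}(\sigma_i)>0,\qquad \Phi_{M_j}(\sigma_i)=0\quad(j<i).$$
So the $\Phi_{M_i}$ are linearly independent. $\square$

## 6. TRIALITARIAN SEVEN-MANIFOLDS

**6.1.** We recall the construction of these manifolds; see [2]. Let $k\subset\mathbb R$ be a totally real number field. Let $G$ be a simply connected $k$-group of type $D_4$ such that

- $G(\mathbb R)=\operatorname{Spin}(7,1)$, and $G$ is compact at the other real places;
- $\operatorname{Gal}(\bar{\mathbb Q}/k)$ permutes the three outer nodes of the Dynkin diagram transitively.

Such groups exist, and their arithmetic subgroups act cocompactly on $\mathbb H^7$. A hyperbolic seven-manifold is *of trialitarian type* if it is commensurable with one of the quotients.

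**6.2.** The three outer nodes correspond to the three irreducible eight-dimensional representations of $G_{\mathbb C}$. These are the vector representation $T$, which gives $\operatorname{Spin}(7,1)\to SO(7,1)$, and the half-spin representations $S^\pm$.

Conjugating an irreducible representation by $\sigma\in\operatorname{Aut}(\mathbb C/k)$ changes its highest weight by the action of $\sigma$ on the Dynkin diagram [23]. By transitivity we can choose $\sigma$ so that the conjugate $T^\sigma$ is isomorphic to $S^+$. For $\gamma\in G(k)$ we have $\sigma(T(\gamma))=T^\sigma(\gamma)$. Hence
$$\sigma\circ T\cong S^+\quad\text{as representations of }G(k).\tag{5}$$

**6.3.** Suppose that a manifold $M$ of trialitarian type is the totally geodesic boundary of $W$. Form the bundle $E$ of 3.3 with the automorphism $\sigma$ of (5). By 3.4, $\int_M\beta_7=0$.

Some finite cover $M'$ of $M$ has the form $\Gamma\backslash\mathbb H^7$, with $\Gamma\subset G(k)$ torsion-free. The pull-back of $E$ to $M'$ also has $\int_{M'}\beta_7=0$. By (5) its monodromy is $S^+\oplus1$. Using the metric of 3.2.3, we find that the same integral is a nonzero multiple of $\operatorname{Vol}(M')$. This contradiction proves Theorem D. $\square$
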